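\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\renewcommand{\Pr}{{\mathbb P}}
\newcommand{\FF}{{\mathfrak F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{Route Lengths in the Three-Dimensional\\ Minimal Spanning Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How far does the route between two nearby vertices stray in the minimal spanning forest of $\Z^3$? We prove that, uniformly over scales, all routes between vertices of a box of radius $r$ stay within distance $R$, except with probability $O((r/R)^\alpha)$. The route length between neighbors has a power-law tail, polynomially heavier than the universal lower bound for invariant trees. Rescaled routes have subsequential limits, which are curves of dimension strictly between $1$ and $3$. The proofs build on recent percolation results of Feng and of Guo, Li and Zeng.
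\end{abstract}

\section{Introduction}
A tree network with a stationary distribution cannot give short routes between all nearby places. The basic result is due to Benjamini et al.\ \cite{blps}, and Aldous \cite{aldous} proved an analog for trees on Poisson points.

\begin{Theorem}[\cite{blps}, in the general form stated in \cite{aldous}]
\label{T:blps}
In an automorphism-invariant random spanning tree of $\Z^2$, the length $D$ of the route between two given neighbors satisfies $\Pr(D\ge i)\ge 1/(8i)$ for all $i\ge1$.
\end{Theorem}

Upper bounds are a different matter. Natural invariant networks arise as local limits of optimal finite trees. As emphasized in \cite{aldous}, such a limit need not be connected, and there are few methods for showing that routes exist at all.

The standard example is the minimal spanning forest. Give the edges of $\Z^d$ independent uniform $[0,1]$ labels. Let $\FF$ consist of those edges which have the least label among the edges leaving some finite set of vertices \cite{lps}. The number of trees in such forests was asked about by Aldous and Steele \cite{as} for Poisson points, and by Newman and Stein \cite{ns} for the lattice.

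In two dimensions there is a single tree \cite{ccn,alexander}. Aizenman, Burchard, Newman and Wilson \cite{abnw} proved scale-invariant estimates on its routes and constructed subsequential scaling limits; see \cite{gps} for later developments. This theory rests on planar duality. For $d\ge7$ there are infinitely many trees \cite{highd}, as predicted in \cite{jr}. We know of no published estimate which confines the routes in any dimension $3\le d\le6$.

This article gives scale-invariant estimates in three dimensions. From now on $d=3$. Write $|x|$ for the supremum norm and $\La_r=\{x:|x|\le r\}$. The \emph{route} between $x$ and $y$ is the path of $\FF$ joining them, if there is one. Its number of edges is $D(x,y)$, and $D=D(0,e_1)$.

\begin{Theorem}
\label{T:main}
There are constants $\alpha,c,C\in(0,\infty)$ such that the following hold.

(a) For $1\le r\le R$,
\[
\Pr(\mbox{every two vertices of $\La_r$ are joined by a route within $\La_R$})\ \ge\ 1-C(r/R)^\alpha .
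\]

(b) For $t\ge1$,
\[
c\,t^{-1+\alpha}\ \le\ \Pr(D>t)\ \le\ C\,t^{-\alpha}.
\]
\end{Theorem}

In particular $\FF$ is a single tree, and the moments of $D$ become infinite at an order strictly between $0$ and $1$. Our second result concerns long routes.

\begin{Theorem}
\label{T:frac}
There is $\alpha>0$ such that the following hold.

(a) $\Pr\big(|x|^{1+\alpha}\le D(0,x)\le|x|^{3-\alpha}\big)\to1$ as $|x|\to\infty$.

(b) Suppose $x_n/n\to x$ and $y_n/n\to y\ne x$ in ${\mathbb R}^3$. The routes from $x_n$ to $y_n$, scaled by $1/n$, are tight as curves, for uniform distance up to reparametrization. Every subsequential limit has Hausdorff dimension in $[1+\alpha,3-\alpha]$ almost surely.
\end{Theorem}

The proofs use two recent results, stated in section \ref{sec:inputs}. One is Feng's path inequality \cite{feng}, a development of the inequality proposed by Kozma and Nitzan \cite{kn}. The other is a theorem of Guo, Li and Zeng \cite{glz} on critical percolation in $\Z^3$. Both are preprints, and the proof in \cite{glz} uses an estimate from a companion paper listed there as in preparation. Our theorems depend on these results.

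Those results concern percolation at one parameter, whereas a route involves all parameters above $p_c$. The danger is that a branch of $\FF$ travels far while still using highly supercritical edges. In the plane, near-critical circuits prevent this \cite{jarai}. We use instead a counting argument, which is the key step (Lemma \ref{L:window}).

Let $p'<p$. A $p$-open crossing of an annulus which avoids every $p'$-open crossing increases the maximal number of disjoint crossings. At the correlation length this number has bounded mean. So the parameters belonging to one scale can be cut into boundedly many intervals, on each of which such avoidance is rare. It follows that long paths of $\FF$ are near-critical, apart from their ends (Lemma \ref{L:forest}). Two branches then have a fixed chance of merging at every scale.

We do not settle dimensions $4$, $5$ and $6$, or the Poisson model. These are discussed in section \ref{sec:rem}.

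\section{Proofs}

\subsection{Notation and two results from percolation theory}
\label{sec:inputs}
Write $\La_r(z)=z+\La_r$ and $\partial\La_r(z)=\{x:|x-z|=r\}$, with radii rounded down. A path \emph{crosses} the annulus $A(r,R)=\La_R\setminus\La_r$ if it meets both $\La_r$ and $\partial\La_R$. Diameters refer to $|\cdot|$, and \emph{disjoint} means vertex-disjoint. A \emph{half-space} is a set $\{x\in\Z^3:\pm x_i\ge h\}$.

An edge is \emph{$p$-open} if its label is at most $p$. Write $\II_p$ for the set of vertices in infinite $p$-open clusters, and $\II^H_p$ for the same set when only edges within $H$ may be used. The constants $c,C$ may change from line to line. For the Harris and BK inequalities see \cite{grimmett}.

Put $\pi(n)=\Pr_{p_c}(0\lr\partial\La_n)$ and $W(r,R)=\Pr_{p_c}(\La_r\lr\partial\La_R)$. By \cite[Theorem 1.1]{glz} there are constants $0<\kappa\le a<1$ and $K_0$ such that
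\begin{gather}
c(r/R)^a\le \pi(R)/\pi(r)\asymp W(r,R)\le C(r/R)^\kappa,\qquad 1\le r\le R, \label{glz1}\\
\Pr_{p_c}(0\lr x\mbox{ in }\La_{K_0|x|})\ge c\,\pi(|x|)^2,\qquad x\ne0. \label{glz2}
\end{gather}

Next consider independent bond percolation on a finite graph, with arbitrary edge probabilities in $[0,1]$. For disjoint vertex sets $S,B$ and any vertex set $T$,
\begin{equation}
\Pr(S\lr B,\ S\nlr T)\ \le\ \Pr(S\lr B)\ \max_\gamma\Pr(\gamma\nlr T)^{1/3}.
\label{feng}
\end{equation}
The maximum is over deterministic paths $\gamma$ from $S$ to their first visit to $B$, regarded as vertex sets. This is \cite[Theorem 2]{feng} when $S$ is one vertex. The general case follows by contracting $S$, which can only decrease $\Pr(\gamma\nlr T)$.

\subsection{Technical lemmas}
The first two lemmas glue connections across an annulus. Second moment arguments with marked points on a path appear in \cite{feng,glz}.

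\begin{Lemma}
\label{L:link}
There is a function $\eta(k)\to0$ as $k\to\infty$ such that, for all $r\ge1$ and any deterministic paths $\gamma,\gamma'$ crossing $A(r,kr)$,
\[
\Pr_{p_c}(\gamma\nlr\gamma'\mbox{ in }A(r,kr))\le\eta(k).
\]
\end{Lemma}
\begin{proof}
Put $K_1=2+8K_0$ and consider $n$ with $r\le n\le kr/K_1$. Choose $w_i\in\gamma$ with $|w_i|=i$ for $n\le i\le2n$, and $w'_j\in\gamma'$ with $|w'_j|=j$ for $5n\le j\le6n$. Let $X$ count the pairs $(i,j)$ for which $w_i\lr w'_j$ in $\La_{K_1n}$. By (\ref{glz1}) and (\ref{glz2}), $\Ex X\ge cn^2\pi(n)^2$.

Let $Y$ count the $i$ with $w_i\lr\partial\La_n(w_i)$, and define $Y'$ similarly. Then $X\le YY'$, and $Y,Y'$ are independent. We claim that two marks at distance $s$ are both counted with probability at most $C\pi(s)\pi(n)$. For $3\le s\le n/2$, independence bounds this probability by $\pi(s/3)^2W(2s,n)$. For $s>n/2$ it is at most $\pi(n/6)^2$, and for $s<3$ it is at most $\pi(n)$. In each case (\ref{glz1}) gives the claim. Since $|w_i-w_l|\ge|i-l|$ and $a<1$,
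\[
\Ex Y^2\le Cn\pi(n)\sum_{s=0}^n\pi(s)\le Cn^2\pi(n)^2 ,
\]
and the same holds for $Y'$. Hence $\Pr(X>0)\ge(\Ex X)^2/\Ex X^2\ge c_1>0$.

By (\ref{glz1}) we can fix $K_2$ with $W(n/K_2,n)\le c_1/2$ for $n\ge K_2$. With probability at least $c_1/2$ the two paths are then connected in $A(n/K_2,K_1n)$. The annulus $A(r,kr)$ contains order $\log k$ disjoint annuli of this form.
\end{proof}

\begin{Lemma}
\label{L:glue}
Consider independent percolation on a finite induced subgraph of $\Z^3$ containing $\La_{kr}$. Suppose the edges within $A(r,kr)$ have probabilities at least $p_c$; the other probabilities are arbitrary. Put $\eps=\eta(k)^{1/3}$.

(a) If $\gamma$ crosses the annulus, and so does every path from $S$ to $B$, then $\Pr(S\lr\gamma)\ge(1-\eps)\Pr(S\lr B)$.

(b) If $S\subseteq\La_r$ and $T\cap\La_{kr}=\emptyset$, then
\[
\Pr(S\lr\partial\La_{kr},\ S\nlr T)\le\big(\eps+\Pr(\La_r\nlr T)\big)^{1/3}.
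\]

(c) If $S,S'\subseteq\La_r$, then
\[
\Pr(S\lr S')\ge\tfrac13(1-\eps)\,\Pr(S\lr\partial\La_{kr})\,\Pr(S'\lr\partial\La_{kr}).
\]
\end{Lemma}
\begin{proof}
Part (a) is (\ref{feng}) with $T=\gamma$, combined with Lemma \ref{L:link}.

For (b), apply (a) to the pair $T,\La_r$. This gives $\Pr(\gamma\nlr T)\le\eps+\Pr(\La_r\nlr T)$ for every crossing $\gamma$, and (\ref{feng}) applies.

For (c), part (a) gives $\Pr(\gamma\lr S')\ge u:=(1-\eps)\Pr(S'\lr\partial\La_{kr})$ for every crossing $\gamma$. Now use (\ref{feng}) with $T=S'$, and the bound $1-(1-u)^{1/3}\ge u/3$.
\end{proof}

Next comes a finite-size criterion whose constants do not depend on the scale. It is a static relative of the block arguments in \cite{gm,kn,feng}.

\begin{Lemma}
\label{L:fs}
There are an integer $K$ and $\delta\in(0,1/2)$, with $W(n,Kn)\le1/2$ for all $n\ge1$, such that the following holds. Suppose $p\ge p_c$ and $\Pr_p(\La_n\nlr\partial\La_{Kn})\le\delta$. If $\gamma$ is a finite path and the half-space $H$ contains $\La_{2Kn}(y)$ for every $y\in\gamma$, then
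\begin{equation}
\Pr(\gamma\cap\II^H_p=\emptyset)\le C\exp(-c\diam(\gamma)/n).
\label{capture}
\end{equation}
\end{Lemma}
\begin{proof}
We will choose $M$ large, then $k$ large, then $\delta$ small. Put
\[
\ell=kn,\quad m=4M\ell,\quad L=km,\quad K=3L/n=12Mk^2,\quad \eps=\eta(k)^{1/3}.
\]
By (\ref{glz1}), $W(n,Kn)\le1/2$ when $k$ is large.

\emph{Seeds.} Take a minimal set $S\subseteq\La_n$ for which $q:=\Pr(S\lr\partial\La_\ell)\ge1/3$. Say the box $\La_\ell$ \emph{succeeds} if exactly one of its open clusters meets both $S$ and $\partial\La_\ell$. If $S$ is a single vertex, success has probability $q$. Otherwise $q<2/3$ by minimality, and by BK success has probability at least $q-q^2\ge2/9$.

Place $M$ disjoint translates of this box inside $\La_m$. Let $\Sigma_0$ be the distinguished cluster of the first one which succeeds, or the empty set if none does. If the corresponding translate of $S$ is connected to $\partial\La_L$, then so is $\Sigma_0$. Applying Lemma \ref{L:glue}(b) in each of the $M$ boxes gives
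\[
\Pr(\Sigma_0\nlr\partial\La_L)\le\eps_1:=(7/9)^M+M(\eps+\delta)^{1/3}.
\]
Define $\Sigma_z\subseteq\La_m(z)$ by translation.

\emph{Joining two seeds.} In this step connections are within $\La_{4L}$. Cover $\partial\La_{3L}$ by $J=J(k)$ boxes $\La_m(z)$ with $|z|=3L$. By the Harris inequality one of them satisfies $\Pr(\La_m\nlr\La_m(z))\le\delta^{1/J}$.

Condition on the edges within these two boxes. This determines $\Sigma_0$ and $\Sigma_z$, and does not affect whether the boxes are connected. Lemma \ref{L:glue}(b) around $0$, with $T=\La_m(z)$, gives after averaging
\[
\Pr(\Sigma_0\nlr\La_m(z))\le\eps_2:=\eps_1+(\eps+\delta^{1/J})^{1/3}.
\]
Use it again around $z$, with $T=\Sigma_0$, and average using Jensen's inequality:
\begin{equation}
\Pr(\Sigma_0\nlr\Sigma_z)\le\eps_1+(\eps+\eps_2)^{1/3}.
\label{bond}
\end{equation}
By the order in which the constants are chosen, the right side can be made arbitrarily small. The same bound holds for each image of $z$ under a symmetry of the cube.

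\emph{A planar block process.} For Euclidean unit vectors $u,v$ and a uniform random symmetry $g$ of the cube,
\begin{equation}
\Ex(u\cdot gv)^2=1/3 .
\label{third}
\end{equation}
So some image $z'$ of $z$ makes an angle with $z$ whose cosine is at most $1/\sqrt3$ in absolute value. On the lattice $\Z z+\Z z'$, declare the bond $\{w,w+z\}$ open if $\Sigma_w\lr\Sigma_{w+z}$ in $\La_{4L}(w)$, and likewise for $z'$. The range of dependence of this bond process is bounded by an absolute constant. By (\ref{bond}) and \cite{lss}, we can fix $M,k,\delta$ so that $\eps\le1/2$ and so that, in any given quadrant of the lattice, the corner is joined to infinity with probability at least $1/2$. Seeds are connected sets, so an infinite path of open bonds gives an infinite open cluster.

\emph{Capturing the path.} We may assume $\diam(\gamma)\ge2L$. By (\ref{third}), after applying a symmetry to the construction, the projection of $\gamma$ on the normal to the plane of $z,z'$ has extent at least $\diam(\gamma)/\sqrt3$. Choose a quadrant whose two generators point weakly into $H$. For $y\in\gamma$ let $V_y$ be the union of the boxes $\La_{4L}(y+w)$ over $w$ in this quadrant. Then $V_y\subseteq H$ and $\Pr(\La_m(y)\lr\infty\mbox{ in }V_y)\ge1/2$.

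Apply Lemma \ref{L:glue}(a) around $y$ in the graph $V_y\cap\La_N$, with $S=V_y\cap\partial\La_N$ and $B=\La_m(y)$, and let $N\to\infty$. This gives
\[
\Pr(\gamma\lr\infty\mbox{ in }V_y)\ge1/4 .
\]
The set $V_y$ lies within Euclidean distance $7L$ of the plane through $y$ spanned by $z,z'$. So there are at least $c\diam(\gamma)/L$ points $y\in\gamma$ with disjoint sets $V_y$, and (\ref{capture}) follows by independence.
\end{proof}

We now assign parameters to scales. For $j\ge1$ let $q_j\in(p_c,1)$ solve
\[
\Pr_{q_j}(\La_{2^j}\nlr\partial\La_{K2^j})=\delta .
\]
Put $p_j=\min(q_1,\dots,q_j)$ and $p_0=1$. We use three properties.
\begin{itemize}
\item[(P1)] If $j\ge1$ and $p\ge p_j$, the conclusion of Lemma \ref{L:fs} holds with $n=2^j$.
\item[(P2)] If $p\le p_j$ and $1\le i\le j$, then $\Pr_p(\La_{2^i}\nlr\partial\La_{K2^i})\ge\delta$.
\item[(P3)] If $j\ge0$, $p\le p_j$ and $R\ge2^j$, the maximal number of disjoint $p$-open paths in $\La_R$ of diameter at least $2K2^j$ has mean at most $C(R/2^j)^3$.
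\end{itemize}
The first two follow by monotonicity. For (P3), cover $\La_R$ by $C(R/2^j)^3$ boxes of radius $2^j$. Each path crosses the translate of $A(2^j,K2^j)$ around one of these boxes. By (P2) and BK, the maximal number of disjoint crossings of one such annulus has mean at most $1/\delta$. When $j=0$, count vertices instead.

\begin{Lemma}
\label{L:finite}
Let $j\ge1$, $n=2^j$, $p_j\le p\le p_{j-1}$ and $R\ge Kn$. Let the half-space $H$ contain $\La_{5R}$. The probability that $\La_{2R}$ meets a finite $p$-open cluster of $H$ of diameter at least $R$ is at most $Ce^{-cR/n}$.
\end{Lemma}
\begin{proof}
Cover $\La_{2R}$ by $C(R/n)^3$ sets $Q=\La_{n/2}(z)$ with $z\in\La_{2R}$, taking instead $Q=\{z\}$ if $j=1$. Fix one of them and put $B=\partial\La_{R/2}(z)$. Work in $H\cap\La_N$, with $T=H\cap\partial\La_N$. Let $E$ be the event that some cluster meets $Q$ and $B$ but not $T$. It is enough to show that $\Pr(E)\le Ce^{-cR/n}$ for all large $N$.

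By (\ref{feng}) and (P1),
\[
\Pr(E,\ Q\nlr T)=\Pr(Q\lr B,\ Q\nlr T)\le Ce^{-cR/n}.
\]
When $j=1$ the left side is $\Pr(E)$. For $j\ge2$ let $\mathcal C$ be the union of the clusters meeting $T$. Given $\mathcal C$, the edges not touching $\mathcal C$ are unconditioned. So $\Pr(E\mid\mathcal C)$ is a decreasing function of $\mathcal C$, and hence of the configuration. The event $Q\nlr T$ is also decreasing and determined by $\mathcal C$. By the Harris inequality and (P2),
\[
\Pr(E,\ Q\nlr T)\ge\Pr(E)\,\Pr(Q\nlr T)\ge\delta\,\Pr(E). \qedhere
\]
\end{proof}

Here is the key lemma, which compares different parameters.

\begin{Lemma}
\label{L:window}
There is a constant $b$ such that, for each $j\ge1$, the interval $[p_j,p_{j-1}]$ can be divided into at most $b$ intervals $[p',p]$ with the following property. For $0<\rho\le R$ and any half-space $H\supseteq\La_{4R}$, the probability that some $p$-open path in $\La_R$ of diameter at least $\rho$ avoids $\II^H_{p'}$ is at most
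\[
C(R/\rho)^3\,(2^j/\rho)^{20}.
\]
\end{Lemma}
\begin{proof}
Write $n=2^j$ and let $p_j\le p'\le p\le p_{j-1}$. Let $u(r)$ be the probability that some $p$-open path in $\La_{2r}$ crosses $A(r,2r)$ and meets only $p'$-open clusters of diameter less than $r$. This event depends only on the labels in $\La_{3r}$.

Consider such a path at scale $20r$, where $r\ge Kn$. The $p'$-open clusters which it meets are finite. By Lemma \ref{L:finite} they all have diameter less than $r$, outside an event of probability $Ce^{-cr/n}$. Cover $\partial\La_{25r}$ and $\partial\La_{35r}$ by boundedly many boxes of radius $r$ centered on them. The path passes through one box of each family, and produces the scale $r$ event around both. These two events are independent. Hence
\begin{equation}
u(20r)\le C_1u(r)^2+Ce^{-cr/n}.
\label{square}
\end{equation}
Put $\theta=20^{-20}$ and $r_i=20^ik_0n$. If the constant $k_0\ge K$ is large enough, induction using (\ref{square}) shows that
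\begin{equation}
C_1u(r_0)\le\theta^2\quad\mbox{implies}\quad C_1u(r_i)\le\theta^{i+2}\ \mbox{ for all }i\ge0.
\label{induct}
\end{equation}

To start the induction, let $\Phi(p)$ be the maximal number of disjoint $p$-open paths in $\La_{2r_0}$ which cross $A(r_0,2r_0)$. A $p'$-open crossing has diameter at least $r_0$. So a path as in the definition of $u(r_0)$ is disjoint from every $p'$-open crossing, and can be added to a maximal family of them. Therefore
\[
u(r_0)\le\Ex\Phi(p)-\Ex\Phi(p').
\]
The function $\Ex\Phi$ is continuous and non-decreasing. By (P3) with $j-1$ in place of $j$, it is at most $Ck_0^3$ on $[p_j,p_{j-1}]$. We can thus divide $[p_j,p_{j-1}]$ into boundedly many intervals, on each of which $\Ex\Phi$ increases by at most $\theta^2/C_1$. For each of these, (\ref{induct}) gives $u(r_i)\le C(n/r_i)^{20}$.

The asserted bound is trivial if $\rho<4r_0$. Otherwise take the largest $r_i\le\rho/4$, and cover $\La_R$ by $C(R/\rho)^3$ boxes of radius $r_i$ centered in $\La_R$. A path of diameter at least $\rho$ crosses the translate of $A(r_i,2r_i)$ around one of them. If it is $p$-open and avoids $\II^H_{p'}$, then either the event defining $u(r_i)$ or the event of Lemma \ref{L:finite} for $p'$ occurs there. A union bound completes the proof.
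\end{proof}

\subsection{Long paths of the forest}
We need one deterministic property of $\FF$.
\begin{quote}
(*) If two vertices of a path of $\FF$ belong to $\II_p$, then all edges of the path between them are $p$-open.
\end{quote}
Indeed, suppose the edge $e$ of largest label between them is not $p$-open. Then both ends of $e$ are joined to infinity by edges of smaller label. So $e$ is not the least edge leaving any finite set.

\begin{Lemma}
\label{L:forest}
Let $j\ge1$ and $1\le\rho\le R$, and let the half-space $H$ contain $\La_{4R}$. There is an event, determined by the labels within $H$ and of probability at least $1-C(R/\rho)^3(2^j/\rho)^{20}$, on which
\begin{itemize}
\item[(i)] every path of $\FF$ in $\La_R$ of diameter at least $\rho$ meets $\II_{p_j}$;
\item[(ii)] every path of $\FF$ in $\La_R$ of diameter at least $5\rho$ contains a $p_j$-open path of diameter at least $\rho$.
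\end{itemize}
\end{Lemma}
\begin{proof}
We may assume $\rho\ge16b\,2^j$. For $1\le i\le j$ put $\rho_i=\rho\,2^{-(j-i)/2}/(16b)$, so that $\rho_i\ge1$. For each of the intervals dividing $[p_i,p_{i-1}]$, exclude the event of Lemma \ref{L:window} with diameter $\rho_i$. The total probability excluded is at most
\[
\sum_{i\le j}Cb\,(R/\rho_i)^3(2^i/\rho_i)^{20}\le C(R/\rho)^3(2^j/\rho)^{20}\sum_{h\ge0}2^{3h/2-10h}.
\]

List all the division points as $1=s_0\ge s_1\ge\dots\ge s_l=p_j$. Let $\gamma$ be a path of $\FF$ in $\La_R$ which avoids $\II_{p_j}$. By (*), each set $\gamma\cap\II_{s_h}$ is an $s_h$-open subpath, and these subpaths decrease from $\gamma$ to the empty set. The difference between consecutive ones consists of at most two $s_h$-open paths. These avoid $\II_{s_{h+1}}$, and so also its subset $\II^H_{s_{h+1}}$. Hence
\[
\diam(\gamma)\le\sum_{i\le j}2b(\rho_i+1)\le4b\sum_{i\le j}\rho_i<\rho ,
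\]
which proves (i).

For (ii), take a subpath whose ends are at least $5\rho$ apart. By (i) it meets $\II_{p_j}$ within distance $2\rho$ of each end. Now apply (*).
\end{proof}

\begin{Corollary}
\label{C:count}
Let $1\le\rho\le R$, and let the half-space $H$ contain $\La_{4R}$. Given the labels of all edges not within $H$, the probability that $\La_R$ contains $k$ disjoint paths of $\FF$ of diameter at least $\rho$ is at most $C(R/\rho)^3k^{-1/2}$.
\end{Corollary}
\begin{proof}
Put $t=k^{1/6}$. We may assume $t\ge10K$. If $\rho<2t$, then $\La_R$ has at most $C(R/\rho)^3k^{1/2}$ vertices, and the bound follows.

Otherwise choose $j\ge1$ with $2^j\le\rho/t<2^{j+1}$, and apply Lemma \ref{L:forest}(ii) with $\rho/5$. Outside an event of probability $C(R/\rho)^3t^{-20}$, each of the paths contains a $p_j$-open path of diameter at least $2K2^j$. By (P3) and Markov's inequality, $k$ disjoint such open paths exist with probability at most $C(Rt/\rho)^3/k$. Both estimates involve only labels within $H$.
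\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
\label{sec:main}
The \emph{invasion} from $x$ starts with the set $\{x\}$, and repeatedly adds the least edge leaving the current set, together with its other end. Its edges belong to $\FF$. For $x\in\La_R$ let $S_x(R)$ be the invaded tree at the time it first meets $\partial\La_R$. Let $\FF_R$ be the union of these trees over $x\in\La_R$, and let $\GG_R$ be generated by the labels within $\La_R$. Then $\FF_R$ is a $\GG_R$-measurable subforest of $\FF$, and it increases with $R$. We will prove (a) in the form
\begin{equation}
\Pr(\La_r\mbox{ lies in one component of }\FF_R)\ge1-C(r/R)^\alpha .
\label{local}
\end{equation}

\paragraph{Two vertices, one scale.}
Let $r=t2^j$ with $j\ge1$, where $t\ge K$ is a large fixed integer. In this paragraph connections are $p_j$-open.

Cover $\partial\La_{10r}$ by boundedly many boxes $\La_{r/2}(z)$ with $|z|=10r$. For each $z$ choose a half-space which contains $\La_{4r}(z)$ and is disjoint from $\La_r$, and apply Lemma \ref{L:forest}(i) in $\La_r(z)$ with $\rho=r/2$. For large $t$ we obtain an event $G$, independent of $\GG_r$ and with $\Pr(G)\ge1/2$, on which every path of $\FF$ crossing $A(r,20r)$ meets $\II_{p_j}$.

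Fix $x,y\in\La_r$, and write $S_x,S_y$ for the vertex sets of $S_x(20r),S_y(20r)$. Fix $k$ with $\eta(k)\le1/8$, and put $L=20kr$. On $G$ both $S_x$ and $S_y$ are connected to $\partial\La_L$. Apply Lemma \ref{L:glue}(c) conditionally on $\GG_{20r}$, and then Jensen's inequality:
\[
\Pr(S_x\lr S_y\mbox{ in }\La_L\mid\GG_r)\ \ge\ \tfrac16\,\Ex\big[\Pr(G\mid\GG_{20r})^2\bigm|\GG_r\big]\ \ge\ \tfrac1{24}.
\]
The event $\La_L\nlr\partial\La_{2L}$ is independent of $\GG_L$. Its probability is at least $c>0$, by (P2) and the Harris inequality, because $L/2^j$ is a constant exceeding $K$.

Suppose both events occur. The union of the $p_j$-open clusters meeting $S_x$ then lies in $\La_{2L-1}$ and meets $S_y$. The invasion from $x$ takes no edge of label above $p_j$ until it has filled this union. So $x$ and $y$ are joined in $\FF_{2L}$. We have shown that this has conditional probability at least $c$ given $\GG_r$.

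Iterating along a geometric sequence of scales, we find $\alpha_1>0$ such that, for all $1\le r\le R$ and $x,y\in\La_r$,
\begin{equation}
\Pr(x,y\mbox{ are not joined in }\FF_R\mid\GG_r)\le C(r/R)^{\alpha_1}.
\label{pair}
\end{equation}

\paragraph{All vertices.}
We may assume $R\ge2r$. Choose, in a $\GG_{2r}$-measurable way, a maximal collection $x_1,\dots,x_N\in\La_r$ for which the trees $S_{x_i}(2r)$ are disjoint. Every vertex of $\La_r$ is joined in $\FF_{2r}$ to some $x_i$. By Corollary \ref{C:count}, $\Pr(N\ge k)\le Ck^{-1/2}$ for every $k$. Since (\ref{pair}) is a conditional bound, it applies, with $2r$ in place of $r$, to the random pairs $x_i,x_l$. So the event in (\ref{local}) fails with probability at most
\[
Ck^{-1/2}+Ck^2(r/R)^{\alpha_1}.
\]
Taking $k$ of order $(R/r)^{\alpha_1/3}$ proves (\ref{local}), and hence (a). A route within $\La_R$ has at most $(2R+1)^3$ edges, so the upper bound in (b) follows after decreasing $\alpha$.

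\paragraph{The lower bound.}
We use the following results of Aizenman and Burchard \cite[Theorems 1.1--1.3]{ab}. Consider, for a sequence $n\to\infty$, random families of lattice paths in a box of side $O(n)$. Call cylinders \emph{well separated} if each is at distance at least its own diameter from the others.
\begin{itemize}
\item[(AB1)] Suppose that, for each $k$, any annulus of radii $1\le r\le R$ is crossed by $k$ separate segments of a path with probability at most $C_k(r/R)^{\lambda(k)}$, where $\lambda(k)\to\infty$. Then the families, scaled by $1/n$, are tight as compact sets of curves.
\item[(AB2)] Suppose there are $\sigma$, $C$ and $\beta<1$ such that any $k$ well separated cylinders, of aspect ratio $\sigma$ and lengths at least $1$, are all traversed lengthwise with probability at most $C\beta^k$. Then there is $s>1$ such that, with probability tending to $1$, all paths of diameter at least $n$ have at least $n^s$ steps. Scaling limits of these paths have Hausdorff dimension at least $s$.
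\end{itemize}

Call an edge of the plane $\Z^2\times\{0\}$ \emph{long} if the route between its ends has diameter at least $n$. Suppose that a circuit in this plane surrounds the origin within $\{2n\le|x|\le4n\}$ and has no long edge. Replace each edge by its route. The edge and its route lie in a box disjoint from the third coordinate axis. So we get a closed walk in $\FF$ which winds once around that axis. This is impossible, because a closed walk in a tree uses each edge equally often in the two directions. By planar duality there is therefore a dual path in $[-5n,5n]^2$, of diameter at least $n$, which crosses only long edges.

The family of dual paths crossing only long edges satisfies the hypothesis of (AB2). Indeed, by (\ref{local}) there is a constant $k_1$ such that $\La_r(z)$ contains no long edge on an event of probability at least $1/2$ determined by the labels in $\La_{k_1r}(z)$, provided $2k_1r<n$. Place such an event at the center of each cylinder, with $r$ exceeding the width by $2$ and with $\sigma$ much larger than $k_1$. The event prevents traversal. Among well separated cylinders of width at least $1$ these events are independent. Among narrower ones, a fixed proportion of them are independent.

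So, with probability tending to $1$, the square contains at least $n^s$ long edges. By invariance $\Pr(D\ge n)\ge cn^{s-2}$ for large $n$. This completes the proof of Theorem \ref{T:main}. \qed

\subsection{Proof of Theorem \ref{T:frac}}

\paragraph{Tightness.}
We check the hypothesis of (AB1) for the paths of $\FF$. For $r\ge2M$, let $N_M$ be the maximal number of disjoint paths of $\FF_{20r}$ in $A(6r,14r)$ of diameter at least $r/M$. Each such path has a piece of diameter at least $r/(2M)$ in one of boundedly many boxes $\La_r(z)$ with $|z|\ge6r$. Corollary \ref{C:count}, with half-spaces disjoint from $\La_r$, gives
\[
\Pr(N_M\ge k\mid\GG_r)\le CM^3k^{-1/2}.
\]
Every component of $\FF_{20r}$ reaches $\partial\La_{20r}$, so at most $N_1$ of them meet the shell $\{9r\le|x|\le11r\}$. A path of $\FF$ meets each component in a subpath, because $\FF$ has no circuits. So if $N_1<M$, every crossing of the shell by $\FF$ contains a path of $\FF_{20r}$ of diameter at least $r/M$.

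Thus $k$ disjoint crossings imply that $N_1\ge M$ or $N_M\ge k$. This event is $\GG_{20r}$-measurable. Given $\lambda$, we can choose $M$ and then $k$ so that its conditional probability given $\GG_r$ is at most $20^{-\lambda}$. Iterating over scales,
\[
\Pr(\mbox{$k$ disjoint paths of $\FF$ cross }A(r,R))\le C_k(r/R)^\lambda .
\]
So (AB1) gives tightness of the paths in any bounded region. Theorem \ref{T:main}(a) confines the scaled route to a bounded region with high probability, and tightness in (b) follows.

\paragraph{Upper bounds.}
Let $r\ge1$ and $s\ge4r$, and choose $j$ with $2^j\le\sqrt{rs}<2^{j+1}$. Suppose $\La_r$ meets a path of $\FF$ with both ends outside $\La_s$. On the event of Lemma \ref{L:forest} with $R=s$ and $\rho=s/2$, the path meets $\II_{p_j}$ on both sides of a visit to $\La_r$. Then $\La_r$ meets $\II_{p_j}$, by (*). This requires crossings of order $\log(s/r)$ disjoint annuli of the form in (P2). So, for some $\alpha_2\in(0,1)$,
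\begin{equation}
\Pr(\La_r\mbox{ meets a path of $\FF$ with both ends outside }\La_s)\le C(r/s)^{\alpha_2}.
\label{trunk}
\end{equation}

Take $r=1$ and sum over translates. The mean number of vertices in $\La_R$ on the route from $0$ to $x$ is at most $CR^{3-\alpha_2}$. With $R=|x|^{1+\alpha_2/6}$, Markov's inequality and Theorem \ref{T:main}(a) give the upper bound in (a).

Similarly, (\ref{trunk}) shows that a limit curve, in a bounded region at a fixed distance from its ends, meets on average $O(\eps^{-3+\alpha_2})$ cubes of the grid of mesh $\eps$. So its dimension is at most $3-\alpha_2$.

\paragraph{Lower bounds.}
The family of $p_j$-open paths in $\La_{2^{j+1}}$ satisfies the hypothesis of (AB2) with $n=2^j$. For a cylinder of width at least $1$, use the event in (P2) at its center, with $2^i$ comparable to the width and $\sigma$ much larger than $K$. For a narrower cylinder, use the event that all edges touching a box of radius $2$ at its center are closed. Its probability is bounded below because $p_j\le p_1<1$. Independence holds as in section \ref{sec:main}.

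Now let $|x|=r$, fix $t\ge5$, and choose $j$ with $2^j\le r/t<2^{j+1}$. The route from $0$ to $x$ starts with a path in $\La_r$ of diameter at least $r$. By Lemma \ref{L:forest}(ii), with probability at least $1-Ct^{-20}$, it contains a $p_j$-open path of diameter $2^j$. That path lies in one of $Ct^3$ fixed translates of $\La_{2^{j+1}}$. Apply (AB2) in each translate, let $r\to\infty$, and then let $t\to\infty$. The exponent in (AB2) does not depend on $t$, so this gives the lower bounds in both (a) and (b). \qed

\section{Remarks}
\label{sec:rem}

\subsection{Finite networks and scaling limits}
An edge of $\FF$ inside a box belongs to the minimal spanning tree of that box. So Theorem \ref{T:main}(a) also holds for the minimal spanning tree of any finite box containing $\La_R$. By (\ref{local}), the routes among all vertices of $\La_r$ can be found from the labels in $\La_R$ alone, with error probability $O((r/R)^\alpha)$.

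Theorem \ref{T:main}(a) also shows that the limits in Theorem \ref{T:frac}(b) do not depend on how the endpoints are approximated. With high probability, all routes between two small distant balls agree outside somewhat larger balls. Uniqueness of the limit law and existence of exact exponents remain open.

\subsection{Dimensions four to six}
Apart from changes in numerical constants, the dimension enters only through (\ref{glz1}) and (\ref{glz2}). Simulations put the one-arm exponent near $0.95$ in four dimensions. So these estimates are plausible there, and our proofs would then apply. In five dimensions the exponent is believed to exceed $1$, and Lemma \ref{L:link} should fail for straight lines. One would need a version of it for the paths which are actually open.

\subsection{The Poisson model}
For the Euclidean minimal spanning forest on Poisson points in ${\mathbb R}^3$, the parameter $p$ becomes the connection radius. Property (*) and the counting argument of Lemma \ref{L:window} have direct analogs. What is missing is a continuum version of the results in section \ref{sec:inputs}. The Steiner tree, also raised in \cite{aldous}, has no comparable description by independent percolation, and our method says nothing about it.

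\end{document}
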